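\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools,hyperref,cleveref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\Del}{\Delta}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\sig}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\conj}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PO}{PO}
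\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}

\title{Complex hyperbolic lattices with arithmetic pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A hybrid in $\PU(n,1)$ is a group generated by arithmetic lattices acting on two orthogonal complex hyperplanes. Hunt proposed hybrids as a way of carrying the Gromov--Piatetski-Shapiro construction of nonarithmetic lattices over to complex hyperbolic space. This paper proves that the proposal fails in every dimension $n \ge 3$: a lattice acting arithmetically on two intersecting hyperplanes is arithmetic. Moreover, for $n \ge 2$, no nonarithmetic lattice shares a Zariski dense subgroup with an arithmetic one. The proofs use the period maps attached to Galois conjugates of the lattice. These maps also give a counterexample, in dimension three, to the nonarithmetic Ax--Schanuel conjecture in the form stated by Baldi and Ullmo.
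\end{abstract}

\section{Introduction}\label{sec:Intro}

Let $\Gam < \PU(n,1)$ be a lattice acting on the unit ball $\bbB^n$ in $\bbC^n$. A \emph{subspace} will mean a complete totally geodesic complex submanifold of $\bbB^n$, and a \emph{hyperplane} is a subspace of complex codimension one. Call a subspace $Y$ \emph{$\Gam$-arithmetic} if its stabilizer $\Gam_Y$ acts on $Y$ as an arithmetic lattice. Following Gromov and Piatetski-Shapiro \cite[\S 0.4]{GPS}, call a group \emph{subarithmetic} if it is Zariski dense and has a finite index subgroup contained in an arithmetic lattice. These are two senses in which $\Gam$ might have an arithmetic piece.

Nonarithmetic real hyperbolic manifolds exist in all dimensions because pieces of arithmetic manifolds can be glued along totally geodesic hypersurfaces \cite{GPS}. For $\PU(n,1)$, nonarithmetic lattices are known only when $n \le 3$ \cite{DM, DPP, Deraux}, and it is a longstanding question whether gluing has a complex analogue; see \cite{Fisher}. There are no totally geodesic real hypersurfaces to glue along, so Hunt proposed an algebraic substitute (see \cite{Paupert}). One takes groups acting as arithmetic lattices on two orthogonal hyperplanes, with a common subgroup acting as a lattice on the intersection. The group they generate is their \emph{hybrid}, and the problem is whether it can be a nonarithmetic lattice.

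Earlier work on this problem has concentrated on $n = 2$. There, Paupert found nondiscrete hybrids \cite{Paupert}, Paupert and Wells studied hybrids inside Picard modular groups \cite{PW}, and Wells realized some of Mostow's nonarithmetic lattices, up to finite index, as hybrids of arithmetic Fuchsian groups \cite{Wells}. The following theorem, proved in \Cref{sec:Hybrid}, settles all remaining dimensions.

\begin{thm}\label{thm:Hybrid}
Let $\Gam < \PU(n,1)$ be a lattice with $n \ge 3$. If two distinct $\Gam$-arithmetic hyperplanes meet in $\bbB^n$, then $\Gam$ is arithmetic. In particular, no nonarithmetic lattice in $\PU(n,1)$ contains a hybrid.
\end{thm}

The hyperplanes may meet at any angle, and their stabilizers need not generate $\Gam$. Wells's examples show that the bound on $n$ is sharp, and the theorem is false for disjoint hyperplanes (Remark~\ref{rem:Sharp}). The next result, proved in \Cref{sec:Field}, treats the other kind of arithmetic piece.

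\begin{thm}\label{thm:Field}
Let $\Gam < \PU(n,1)$ be a lattice with $n \ge 2$. Then
\[ \bbQ(\Tr \Ad(\Del)) = \bbQ(\Tr \Ad(\Gam)) \]
for every Zariski dense subgroup $\Del < \Gam$. If $\Gam$ contains a subarithmetic subgroup, then $\Gam$ is arithmetic.
\end{thm}

Gromov and Piatetski-Shapiro asked whether every real hyperbolic lattice, perhaps in large dimension, contains a subarithmetic subgroup \cite[\S 0.4]{GPS}. By \Cref{thm:Field}, the complex version of their question has a negative answer for \emph{every} nonarithmetic lattice with $n \ge 2$.

The closest earlier obstruction is that $\Tr \Ad(\Gam)$ consists of totally real algebraic integers \cite{BFMS, BU}. This excludes analogues of the lattices in \cite{Agol, BelT}, which are nonarithmetic because their traces are not integral. It does not exclude the original mechanism of \cite{GPS}, in which gluing enlarges the trace field \cite{Mila}. \Cref{thm:Field} does. Neither theorem decides whether nonarithmetic lattices exist for $n \ge 4$, but \Cref{thm:Hybrid} constrains their possible shape.

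\begin{cor}\label{cor:Flag}
Suppose that a nonarithmetic lattice $\Gam < \PU(n,1)$, $n \ge 3$, contains $n-1$ complex reflections whose mirrors intersect in a complex geodesic. Then there are subspaces $\bbB^2 \subset \bbB^3 \subset \dots \subset \bbB^n$, cut out by these mirrors, on each of which the stabilizer acts as a nonarithmetic lattice.
\end{cor}

Compare Yu's recent discovery of a new nonarithmetic lattice in $\PU(2,1)$ on a mirror of a lattice in $\PU(3,1)$ \cite{Yu}.

The method comes from Stover \cite{Stover}. He restricts the period maps of the Galois conjugates of a lattice in $\PU(2,1)$ to a totally geodesic curve and finds that they become equivariant holomorphic self-maps of the disk, whatever the ambient period domain. Here the information flows the other way. On an arithmetic hyperplane the restriction must be constant or isometric, and its restrictions to two intersecting hyperplanes control the whole map. The Schwarz lemma then handles every case but one, which has target the symmetric space of $\SU(2,2)$ and requires a second-order argument. The use of the Schwarz lemma to control trace fields has one-dimensional precedents in work of Schmutz Schaller and Wolfart on modular embeddings \cite{SSW}, and \Cref{thm:Field} is analogous to a theorem of Kenyon and Smillie for Veech groups \cite{KS}.

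\medskip

The last result concerns hyperplanes whose stabilizers are large but are not lattices. Let $X = \Gam \bs \bbB^n$ and let $\Pi \subset \bbB^n \times X$ be the graph of the projection. Suppose that $S \subset \bbB^n \times X$ is algebraic and $U$ is a positive-dimensional component of $S \cap \Pi$ with $\dim S < \dim U + n$. The \emph{nonarithmetic Ax--Schanuel conjecture} asserts that $U$ projects into a proper totally geodesic subvariety of $X$. The following is proved in \Cref{sec:AS}.

\begin{thm}\label{thm:AS}
Let $\Gam$ be a torsion-free subgroup of finite index in the Deligne--Mostow lattice with weights $(3,3,3,3,5,7)/12$. Every nonempty open subset of $X = \Gam \bs \bbB^3$ meets an irreducible algebraic curve $C$ such that:
\begin{enumerate}
\item $C$ is contained in no proper totally geodesic subvariety of $X$;
\item an analytic component of the preimage of $C$ lies in a hyperplane $Y$;
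\item $\Gam_Y$ acts on $Y$ as a Zariski dense subgroup of $\PU(2,1)$ of infinite covolume.
\end{enumerate}
\end{thm}

Taking $S = Y \times C$ gives $\dim S = 3$ and $\dim U = 1$, so the conjecture is false. This contradicts the literature. The conjecture is stated as a theorem in \cite[Thm.\ 1.2.2]{BU}, and \Cref{thm:AS} is also incompatible with \cite[Thm.\ 1.3.2, Cor.\ 1.3.3]{BU}. The author knows of no published correction. The results of \cite{BU} used below are not affected. The construction of the period maps precedes those statements, and the finiteness of maximal totally geodesic subvarieties was proved independently in \cite{BFMS}. The Ax--Schanuel theorems of \cite{BT, BCFN}, whose conclusions concern monodromy, are also unaffected.

\section{Preliminaries}\label{sec:Prelims}

\subsubsection*{Subspaces and holomorphic maps}

Fix a hermitian form $h$ of signature $(n,1)$ on $V = \bbC^{n+1}$ and regard $\bbB^n$ as the space of negative lines. A subspace $Y$ is then the set of negative lines in a linear subspace $W \subseteq V$, called its \emph{span}.

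If $Y$ has positive dimension, then $\Gam_Y \bs Y$ has finite volume if and only if the $\Gam$-translates of $Y$ form a locally finite family; see \cite[Thm.\ 1.13]{Rag} and \cite[\S 2]{Shah}. Call such a subspace \emph{$\Gam$-closed}. For example, the mirror of a complex reflection in $\Gam$ is $\Gam$-closed by proper discontinuity.

\begin{lem}\label{lem:Intersect}
If $Y_1$ and $Y_2$ are $\Gam$-closed and $Y_0 = Y_1 \cap Y_2$ has positive dimension, then $\Gam_{Y_1} \cap \Gam_{Y_2}$ acts on $Y_0$ with finite covolume.
\end{lem}
\begin{proof}
A compact set meets finitely many translates of $Y_1$ and of $Y_2$, hence finitely many translates of $Y_0$. Thus $Y_0$ is $\Gam$-closed. Its stabilizer permutes the finitely many translates of $Y_1$ and $Y_2$ containing it, so $\Gam_{Y_1} \cap \Gam_{Y_2}$ has finite index in $\Gam_{Y_0}$.
\end{proof}

Three standard properties of a holomorphic map $f : \bbB^n \to \bbB^n$ are needed \cite[Ch.\ 2, 8]{Rudin}. It is $1$-Lipschitz for the complex hyperbolic metric. If its differential at one point is an isometry, then $f$ is an automorphism. Finally, its fixed set is either empty or a subspace, possibly a point.

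\subsubsection*{Variations of Hodge structure}

Let $\Lam$ be the fundamental group of a smooth quasiprojective variety with universal cover $Y$. A \emph{variation} on a complex representation $U$ of $\Lam$ will mean a polarized complex variation of Hodge structure. This consists of an invariant hermitian form $h_U$ and an equivariant family of orthogonal decompositions
\[ U = \bigoplus_j H^j(y), \qquad y \in Y, \]
with $(-1)^j h_U$ positive definite on $H^j(y)$. Each $F^j = \bigoplus_{i \ge j} H^i$ is required to vary holomorphically, with derivative in $F^{j-1}$. The \emph{period map} sends $y$ to the flag $F^\bullet(y)$. Its derivative along a tangent vector $u$ is an operator $\theta(u)$ that lowers the degree $j$ by one, and these operators commute. Hodge numbers are listed in order of decreasing degree. For instance, the span $W$ of a subspace carries the \emph{tautological} variation, with $H^1(y) = y$ and $H^0(y) = y^\perp \cap W$.

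By \cite[\S 1.12--1.13]{Deligne}, every variation is a direct sum of variations on irreducible representations, and each isotypic component of $U$ is a subvariation. On an irreducible representation a variation is unique, up to shifting degrees and scaling the form. In the irreducible case no proper nonzero $F^j$ can be constant. Therefore the degrees that occur are consecutive, and no component of $\theta$ between two of them vanishes identically. In particular, an irreducible variation has definite form exactly when it is concentrated in one degree.

\subsubsection*{Galois conjugates}

Assume $n \ge 2$ and set $k = \bbQ(\Tr \Ad(\Gam))$. This field is a commensurability invariant \cite[\S 12.2]{DM}, so in proving \Cref{thm:Hybrid,thm:Field} one may pass to finite index and take $\Gam$ to be a torsion-free subgroup of $\SU(n,1)$. For $\sig \in \Aut(\bbC)$, applying $\sig$ to coordinates gives a representation $V^\sig$ of $\Gam$, written $\gam \mapsto \gam^\sig$. It also takes a linear subspace $W \subseteq V$ to a linear subspace $W^\sig \subseteq V^\sig$, respecting sums and intersections.

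The first three parts of the next theorem rest on work of Simpson \cite{Simpson}, Mochizuki \cite{Mochizuki}, and Esnault--Groechenig \cite{EG}; see \cite[Thm.\ 1.3.1]{BU} and the summary in \cite[\S 2]{Stover}. Given the first part, the last is the usual arithmeticity criterion \cite[Cor.\ 12.2.8]{DM}.

\begin{thm}\label{thm:Known}
After passing to a subgroup of finite index, the following hold.
\begin{enumerate}
\item The field $k$ is a totally real number field, and $\Tr \Ad(\Gam)$ consists of algebraic integers.
\item Each $V^\sig$ carries a variation. Write $h_\sig$ for its form and $\phi_\sig : \bbB^n \to D_\sig$ for its period map.
\item Choose one $\sig$ above each real place of $k$, including the identity. Then $\psi = (\phi_\sig) : \bbB^n \to \prod D_\sig$ is the lifted period map of a polarized integral variation of Hodge structure on $\Gam \bs \bbB^n$. Its algebraic monodromy group is the $\bbQ$-simple group $\wh{\bfG}$ obtained by restriction of scalars from a $k$-form of $\PU(n,1)$.
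\item The lattice $\Gam$ is arithmetic if and only if $h_\sig$ is definite whenever $\sig$ is not the identity on $k$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:Twist}
Let $W$ be a representation of a group $\Del$ with Zariski dense image in $\PGL(W)$. If $\sig \in \Aut(\bbC)$ fixes the adjoint traces of this image, then $W^\sig$ is isomorphic to $W \otimes \chi$ or $W^* \otimes \chi$ for some character $\chi$ of $\Del$.
\end{lem}
\begin{proof}
The adjoint representations attached to $W$ and $W^\sig$ are irreducible with the same character, so they are isomorphic. An isomorphism between them identifies the Zariski closures of the two images. The two projective representations therefore differ by an automorphism of $\PGL(W)$, and every such automorphism is inner up to duality.
\end{proof}

\section{The proof of \Cref{thm:Field}}\label{sec:Field}

The goal is to show that an automorphism fixing the adjoint traces of $\Del$ produces an isometry of $\bbB^n$. The first step is to obtain a map to which the Schwarz lemma applies. For cocompact $\Gam$ this can also be extracted from work of Carlson and Toledo \cite{CT}, and the rank computation below appears for $n = 2$ in \cite{LS}.

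\begin{prop}\label{prop:Hol}
If $\pm h_\sig$ has signature $(n,1)$, then there is a holomorphic or conjugate holomorphic map $f : \bbB^n \to \bbB^n$ with $f(\gam z) = \gam^\sig f(z)$ for all $\gam \in \Gam$.
\end{prop}
\begin{proof}
The degrees are consecutive and the signs alternate, so the Hodge numbers are $(1,n)$, $(n,1)$, or $(r,1,s)$ with $r, s \ge 1$. In the first two cases the one-dimensional summand defines $f$. It remains to exclude the third.

In that case $\theta$ has two components, $\theta'$ mapping into the middle line and $\theta''$ mapping out of it. Commutativity reads
\[ \theta''(u) \otimes \theta'(v) = \theta''(v) \otimes \theta'(u). \]
At a general point there is a vector $v$ with $\theta'(v)$ and $\theta''(v)$ both nonzero. The identity then forces every $\theta(u)$ to be a multiple of $\theta(v)$. Thus $\phi_\sig$ has generic rank one, and every component of every fiber has codimension at most one.

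The theorem of Bakker and Tsimerman \cite[Thm.\ 1.1]{BT} includes the following statement. If $S$ is an algebraic subvariety of the compact dual of $\prod D_\sig$ and a component $U$ of $\psi^{-1}(S)$ has smaller codimension than $S$, then $U$ projects into a proper weakly special subvariety $Z$ of $\Gam \bs \bbB^n$. Since $\dim D_\sig > 1$, this applies to a fiber of $\phi_\sig$ through a Hodge generic point. The resulting $Z$ has positive dimension because $n \ge 2$.

Now $Z$ is Hodge generic, so its connected algebraic monodromy group is a normal $\bbQ$-subgroup of $\wh{\bfG}$ \cite{Andre}. It is a proper subgroup, as $Z$ is a proper weakly special subvariety. Hence it is trivial, and $\psi$ is constant on lifts of $Z$. This is impossible, since one factor of $\psi$ is the identity of $\bbB^n$.
\end{proof}

\begin{lem}\label{lem:Commute}
A holomorphic or conjugate holomorphic map $f : \bbB^n \to \bbB^n$ that commutes with a discrete Zariski dense subgroup $\Del < \PU(n,1)$ is an isometry.
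\end{lem}
\begin{proof}
Let $\de \in \Del$ be loxodromic with axis $A$ and translation length $\ell$. For $x \in A$,
\[ d(f(x), \de f(x)) = d(f(x), f(\de x)) \le \ell, \]
so $f(x) \in A$. Parametrize $A$ by arc length. Then $f(t) - t$ is nonincreasing and $\ell$-periodic, so $f$ acts on $A$ by a translation.

Since $\Del$ is nonelementary, it has another axis $A'$ with no endpoint in common with $A$, and $f$ preserves $A'$ as well. For $x \in A$ and $x' \in A'$, the distances $d(f^m(x), f^m(x'))$ are bounded. Therefore $f^m(x)$ cannot tend to an endpoint of $A$, and the translation is trivial.

The fixed set of the holomorphic map $f \circ f$ is thus a nonempty $\Del$-invariant subspace. Zariski density implies that it is $\bbB^n$. So $f$ is a $1$-Lipschitz involution, hence an isometry.
\end{proof}

\begin{proof}[Proof of \Cref{thm:Field}]
Passing to finite index in $\Gam$ leaves $k$ unchanged and cannot enlarge the trace field of $\Del$, so assume that \Cref{thm:Known} applies. Let $\sig \in \Aut(\bbC)$ fix $\bbQ(\Tr \Ad(\Del))$ pointwise. It suffices to show that $\sig$ fixes $k$ pointwise.

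Following $\sig$ by complex conjugation replaces $V^\sig$ with its dual and does not change $\sig$ on the totally real field $k$. By Lemma~\ref{lem:Twist}, one can therefore identify $V^\sig$ with $V$ so that $\de^\sig = \chi(\de) \de$ for all $\de \in \Del$. Determinants give $\chi^{n+1} = 1$. Thus $h_\sig$ is invariant under the irreducible group $\Del$, so it is a multiple of $h$. The map $f$ from Proposition~\ref{prop:Hol} commutes with $\Del$, and is an isometry by Lemma~\ref{lem:Commute}. It conjugates the action of each $\gam \in \Gam$ to that of $\gam^\sig$, whence
\[ \sig(\Tr \Ad(\gam)) = \Tr \Ad(\gam^\sig) = \Tr \Ad(\gam). \]
This proves the first assertion.

Suppose now that $\Del$ also lies in an arithmetic lattice $\Lam$. By the first assertion, $k \subseteq \bbQ(\Tr \Ad(\Lam))$. If $\sig$ is not the identity on $k$, then $\Lam^\sig$ is bounded, and so is $\Del^\sig$. A bounded irreducible group preserves only definite nonzero hermitian forms, so $h_\sig$ is definite. Hence $\Gam$ is arithmetic by \Cref{thm:Known}.
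\end{proof}

\section{The proof of \Cref{thm:Hybrid}}\label{sec:Hybrid}

Assume $n \ge 3$, take $\Gam$ as in \Cref{thm:Known}, and fix $\sig \in \Aut(\bbC)$. The starting point is the version for arithmetic hyperplanes of \cite[Prop.\ 3.1]{Stover}.

\begin{prop}\label{prop:Restrict}
Let $Y$ be a $\Gam$-arithmetic hyperplane with span $W$. Along $Y$, the variation $V^\sig$ is the orthogonal sum of a subvariation $W^\sig$ and a line of constant degree. Up to a shift of degrees and scaling of the form, $W^\sig$ is one of the following:
\begin{itemize}
\item[\textup{(a)}] a variation concentrated in one degree;
\item[\textup{(b)}] the tautological variation $W$, twisted by a unitary character;
\item[\textup{(c)}] the dual of the tautological variation, twisted by a unitary character.
\end{itemize}
\end{prop}
\begin{proof}
By Borel density, $\Gam_Y$ has Zariski dense image in $\PGL(W)$. Thus $V^\sig$ is the sum of the irreducible representation $W^\sig$ of $\Gam_Y$ and a line. These are its isotypic components, which gives the first statement. Since $W^\sig$ has a nondegenerate invariant hermitian form, $\det W^\sig$ is a unitary character.

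If $\sig$ is not the identity on the adjoint trace field of the lattice induced on $Y$, then arithmeticity makes the projective representation on $W^\sig$ bounded. Then $W^\sig$ is itself bounded, its form is definite, and (a) holds. Otherwise Lemma~\ref{lem:Twist} gives $W^\sig \cong W \otimes \chi$ or $W^* \otimes \chi$, and determinants show that $\chi$ is unitary. Uniqueness of the variation on an irreducible representation gives (b) or (c).
\end{proof}

Now let $Y_1$ and $Y_2$ be distinct $\Gam$-arithmetic hyperplanes that meet. Set
\[ Y_0 = Y_1 \cap Y_2, \qquad \Gam_0 = \Gam_{Y_1} \cap \Gam_{Y_2}, \]
and let $W_i$ be the span of $Y_i$. Then $V^\sig = W_1^\sig + W_2^\sig$ and $W_0^\sig = W_1^\sig \cap W_2^\sig$. Since $Y_0$ has dimension $n - 2 \ge 1$, Lemma~\ref{lem:Intersect} shows that $\Gam_0$ acts on it with finite covolume. In particular, $W_0$ is an irreducible representation of $\Gam_0$ of dimension at least two.

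\begin{lem}\label{lem:Cases}
One of the following holds:
\begin{enumerate}
\item $h_\sig$ is definite;
\item $\sig$ is the identity on $k$;
\item $n = 3$, the Hodge numbers of $V^\sig$ are $(2,2)$ and, after renumbering, $W_1^\sig$ has type \textup{(b)} and $W_2^\sig$ has type \textup{(c)}.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $x \in Y_0$. Both $W_1^\sig$ and $W_2^\sig$ are graded subspaces for the Hodge decomposition at $x$, so $W_0^\sig$ is graded too.

For $i = 1, 2$, the only irreducible $\Gam_0$-submodule of $W_i^\sig$ of dimension greater than one is $W_0^\sig$. In type (b) it therefore corresponds to $W_0$ and has Hodge numbers $(1,n-2)$. In type (c) it has Hodge numbers $(n-2,1)$, and in type (a) it lies in one degree. Consequently, if one of $W_1^\sig, W_2^\sig$ has type (a), then both do, in the same degree. Their sum $V^\sig$ then lies in that degree, and $h_\sig$ is definite.

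Otherwise, $W_1^\sig$ and $W_2^\sig$ both occupy the same two degrees as $W_0^\sig$. The Hodge numbers of $V^\sig$ are obtained by adding those of $W_1^\sig$ and $W_2^\sig$ and subtracting those of $W_0^\sig$. If the two types differ, then $(1,n-2) = (n-2,1)$ and the third conclusion holds.

If the types agree, then $V^\sig$ has Hodge numbers $(1,n)$ or $(n,1)$. Thus $D_\sig$ is biholomorphic to $\bbB^n$, and Proposition~\ref{prop:Restrict} says that $\phi_\sig$ embeds each of $Y_1$ and $Y_2$ isometrically. By the Schwarz lemma, the hermitian form
\[ u \longmapsto \|u\|^2 - \|d\phi_\sig(u)\|^2 \]
on $T_x \bbB^n$ is positive semidefinite, so its null vectors form a linear subspace. That subspace contains $T_x Y_1$ and $T_x Y_2$, hence is everything. Therefore $\phi_\sig$ is an isometry conjugating each $\gam$ to $\gam^\sig$, and $\sig$ is the identity on $k$.
\end{proof}

The third case is consistent with the Schwarz lemma. It is ruled out by a second derivative of the period map, which would define a holomorphic affine connection on the hyperbolic curve $\Gam_0 \bs Y_0$.

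\begin{prop}\label{prop:Mixed}
The third case of Lemma~\textup{\ref{lem:Cases}} does not occur.
\end{prop}
\begin{proof}
Suppose that it does, and shift degrees so that they are $1$ and $0$. Choose an orthonormal basis $e_0, e_1$ of $W_0$ with $e_0$ negative, and unit vectors $e_2 \in W_1$ and $e_3 \in W_2$ orthogonal to $W_0$. Give the line spanned by $e_0 + a e_1 + b e_2 + c e_3$ the coordinates $(a,b,c)$. Then $Y_1 = \{c = 0\}$, $Y_2 = \{b = 0\}$, and $Y_0$ is the disk $|a| < 1$.

\medskip
\noindent\emph{Coordinates on the target.} The identification in (b) takes $e_0, e_1, e_2$ to an orthonormal basis $\ep_0, \ep_1, \ep_2$ of $W_1^\sig$, with $\ep_0, \ep_1$ spanning $W_0^\sig$. Complete this to an orthonormal basis of $V^\sig$ by a vector $\ep_3$, which is negative. The negative plane $H^1(a,b,c)$ has a unique basis of the form
\[ \ep_0 + Z_{11} \ep_1 + Z_{21} \ep_2, \qquad \ep_3 + Z_{12} \ep_1 + Z_{22} \ep_2. \]
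The matrix $Z = (Z_{ij})$ is holomorphic on $\bbB^3$ and has operator norm less than one.

Along $Y_1$, the plane $H^1$ is spanned by $\ep_0 + a \ep_1 + b \ep_2$ and $\ep_3$. Along $Y_2$ it lies in $W_2^\sig$, which has Hodge numbers $(2,1)$. Evaluating at the origin shows that $W_2^\sig$ is spanned by $\ep_0, \ep_1, \ep_3$, so $Z_{21} = Z_{22} = 0$ on $Y_2$. By (c), the map $(Z_{11}, Z_{12})$ is a biholomorphism from $Y_2$ to the unit ball in $\bbC^2$. It sends $(a,0,0)$ to $(a,0)$, so it equals $(a, e^{it} c)$ for some real $t$. Rescale $\ep_3$ to make $t = 0$. A holomorphic function vanishing on $Y_1 \cup Y_2$ is divisible by $bc$, and so
\begin{equation}\label{eq:Z}
Z(a,b,c) = \begin{pmatrix} a & c \\ b & 0 \end{pmatrix} + bc \, R(a,b,c)
\end{equation}
for a holomorphic matrix $R$. Define $s(a) = R_{22}(a,0,0)$.

For fixed $a$, the ball contains the bidisk $|b|, |c| < \frac12 (1 - |a|^2)^{1/2}$. Since $|Z_{22}| < 1$, the Cauchy estimates give
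\begin{equation}\label{eq:Bound}
|s(a)| \le \frac{4}{1 - |a|^2}.
\end{equation}

\medskip
\noindent\emph{The transformation law.} An element $\gam \in \Gam_0$ preserves $W_0$, $\bbC e_2$, and $\bbC e_3$. After multiplication by a scalar, it acts on $W_0$ by a matrix
\[ \begin{pmatrix} p & q \\ \conj{q} & \conj{p} \end{pmatrix} \in \SU(1,1) \]
and on $e_2, e_3$ by scalars $\lam, \mu$. With $j(a) = p + qa$, its action on $\bbB^3$ is
\[ \gam(a,b,c) = \left(\gam a, \frac{\lam b}{j(a)}, \frac{\mu c}{j(a)}\right), \qquad \gam a = \frac{\conj{q} + \conj{p} a}{j(a)}. \]
Likewise $\gam^\sig$ preserves $W_0^\sig$, $\bbC \ep_2$, and $\bbC \ep_3$. By equivariance along $Y_0$, a scalar multiple of $\gam^\sig$ acts on $W_0^\sig$ by the same matrix. Let $\lam'$ and $1/\mu'$ be its eigenvalues on $\ep_2$ and $\ep_3$. Applying it to the basis of $H^1$ and renormalizing yields
\begin{gather*}
Z_{21} \circ \gam = \frac{\lam' Z_{21}}{j(Z_{11})}, \qquad Z_{12} \circ \gam = \frac{\mu' Z_{12}}{j(Z_{11})}, \\
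Z_{22} \circ \gam = \lam' \mu' \left(Z_{22} - \frac{q Z_{12} Z_{21}}{j(Z_{11})}\right).
\end{gather*}
Restricting the first two identities to $Y_1$ and $Y_2$ gives $\lam' = \lam$ and $\mu' = \mu$. Substitute \eqref{eq:Z} into the third, divide by $bc$, and set $b = c = 0$. The result is
\begin{equation}\label{eq:Law}
\frac{s(\gam a)}{j(a)^2} = s(a) - \frac{q}{j(a)}.
\end{equation}

\medskip
\noindent\emph{The contradiction.} The derivative of $a \mapsto \gam a$ is $j(a)^{-2}$, so \eqref{eq:Law} says that $\gam^*(s \, da) = s \, da - dj/j$. Also $1 - |\gam a|^2 = (1 - |a|^2)/|j(a)|^2$. It follows that
\[ \eta = s \, da - \partial \log(1 - |a|^2) = \left(s(a) + \frac{\conj{a}}{1 - |a|^2}\right) da \]
is invariant under $\Gam_0$. It is bounded in the hyperbolic metric by \eqref{eq:Bound}, and
\[ d\eta = \frac{d\conj{a} \wedge da}{(1 - |a|^2)^2} \]
is a nonzero constant multiple of the area form. The surface $\Gam_0 \bs Y_0$ has finite area, so it is closed or is exhausted by compact subsurfaces whose boundary lengths tend to zero. Stokes' theorem now shows that its area is zero, which is absurd.
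\end{proof}

\begin{proof}[Proof of \Cref{thm:Hybrid}]
By Lemma~\ref{lem:Cases} and Proposition~\ref{prop:Mixed}, the form $h_\sig$ is definite whenever $\sig$ is not the identity on $k$. Thus $\Gam$ is arithmetic by \Cref{thm:Known}. If a lattice $\Gam$ contains a hybrid, then on each of the two defining hyperplanes it induces a discrete group containing an arithmetic lattice. Both hyperplanes are then $\Gam$-arithmetic, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Flag}]
Use descending induction on dimension, starting from $\bbB^n$. Suppose that $Y$ is an intersection of $n - m$ of the mirrors, with $m \ge 3$, and that $\Gam_Y$ acts on $Y$ as a nonarithmetic lattice. The other $m - 1 \ge 2$ mirrors cut out distinct hyperplanes of $Y$ with a common point. By Lemma~\ref{lem:Intersect}, their stabilizers in $\Gam_Y$ act on them as lattices. \Cref{thm:Hybrid}, applied to $Y$, shows that one of these lattices is nonarithmetic.
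\end{proof}

\begin{rem}
Proposition~\ref{prop:Mixed} covers the closest analogue of the construction in \cite{GPS}. Picard modular groups in $\PU(2,1)$ over different imaginary quadratic fields each contain a Fuchsian subgroup commensurable with $\SL_2(\bbZ)$, so one can form their hybrid in $\PU(3,1)$. An automorphism $\sig$ fixing one field and conjugating the other gives types (b) and (c). Such a hybrid is therefore contained in no lattice at all.
\end{rem}

\begin{rem}\label{rem:Sharp}
The nonarithmetic lattice in \Cref{thm:AS} does have arithmetic hyperplanes. Merging points of weights $3/12$ and $7/12$ gives a mirror carrying the Deligne--Mostow lattice with weights $(3,3,3,5,10)/12$, which is arithmetic \cite[\S 12, 14]{DM}. Thus the hyperplanes in \Cref{thm:Hybrid} must be assumed to meet.
\end{rem}

\section{The proof of \Cref{thm:AS}}\label{sec:AS}

In this example the conjugate period map is classical, and \Cref{thm:Known} is not needed. A rational hyperplane imposes one equation on each of two period maps, and two equations on a threefold leave a curve. Density arguments of this kind are well known in Hodge theory; see \cite{CP, KU}.

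Let $M$ be the moduli space of six distinct ordered points on $\bbP^1$, normalized as $(t_1, t_2, t_3, 1, 0, \infty)$. Over $M$ consider the smooth projective curves with affine equation
\[ y^{12} = x^5 (x-1)^3 (x - t_1)^3 (x - t_2)^3 (x - t_3)^3. \]
Let $P$ be the part of their rational first cohomology on which the deck group acts by primitive characters. It is a four-dimensional vector space over $E = \bbQ(\zeta_{12})$, and it underlies a polarized variation of Hodge structure of weight one with an integral lattice. There is an eigenspace decomposition
\[ P \otimes_\bbQ \bbC = P_1 \oplus P_5 \oplus P_7 \oplus P_{11}, \]
with $P_{12-r}$ the complex conjugate of $P_r$. Projection identifies $P \otimes_\bbQ \bbR$ with $P_1 \oplus P_5$, so $P$ is dense in $P_1 \oplus P_5$.

The weights attached to $P_1$ are $(3,3,3,3,5,7)/12$. Multiplying by $5$ and taking fractional parts gives the weights $(3,3,3,3,1,11)/12$ for $P_5$. Both lists have sum $2$. The following facts are then due to Deligne and Mostow \cite[Cor.\ 2.21, Prop.\ 3.9, Thm.\ 11.4, \S 12, \S 14]{DM}.
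\begin{itemize}
\item[$\star$] For $r = 1, 5$, the intersection form on $P_r$, suitably normalized, is hermitian of signature $(3,1)$. The line $P_r^{1,0}$ is negative, with orthogonal complement $P_r^{0,1}$.
\item[$\star$] These lines define local biholomorphisms $w_1, w_5 : \wt{M} \to \bbB^3$ on the universal cover of $M$.
\item[$\star$] The projective monodromy group of $P_1$ is a nonarithmetic lattice, and $w_1$ identifies $M$ with a Zariski open subset of its ball quotient.
\end{itemize}
Let $X^\circ \subset X$ be the preimage of $M$. It is a finite unramified cover of $M$.

\begin{proof}[Proof of \Cref{thm:AS}]
Since $\Gam$ is nonarithmetic, $X$ has only finitely many maximal proper totally geodesic subvarieties of positive dimension \cite{BFMS}. Shrink the given open set so that it lies in $X^\circ$ and misses all of them. Let $\Omega \subset \wt{M}$ be its preimage.

For $v \in P$ whose components $v_1$ and $v_5$ are positive vectors, put
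\[ T_v = \left\{m \in \wt{M} \ : \ w_1(m) \perp v_1 \text{ and } w_5(m) \perp v_5\right\}. \]
The complexification of $Ev$ is spanned by $v_1$, $v_5$, and their complex conjugates. Hence $Ev$ is a Hodge substructure at $m$ exactly when $v_1$ and $v_5$ each have pure type. Being positive, they can only have type $(0,1)$, so this happens exactly when $m \in T_v$. In other words, $T_v$ is the locus where the rational orthogonal projection $\pi_v : P \to Ev$ is a Hodge class. By Cattani, Deligne, and Kaplan \cite{CDK}, each irreducible component of $T_v$ maps onto an algebraic subvariety of $X^\circ$.

Fix $m \in \Omega$. Since $w_1$ and $w_5$ are local biholomorphisms, there are positive vectors $u_1 \in P_1$ and $u_5 \in P_5$ such that the surfaces $w_1^{-1}(u_1^\perp)$ and $w_5^{-1}(u_5^\perp)$ meet transversally at $m$. Choose $v \in P$ with $(v_1, v_5)$ close to $(u_1, u_5)$. By the implicit function theorem, $T_v$ has a one-dimensional component meeting $\Omega$. Its image in $X^\circ$ is an algebraic curve. Let $C$ be the closure of that curve in $X$, and let $Y \subset \bbB^3$ be the hyperplane with span $W = v_1^\perp$.

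The first assertion holds by the choice of $\Omega$. The second holds because $w_1(T_v) \subseteq Y$; write $\wt{C} \subset Y$ for the resulting component of the preimage of $C$. If $\Gam_Y \bs Y$ had finite volume, then its image would be a proper totally geodesic subvariety containing $C$. Thus $\Gam_Y$ has infinite covolume.

It remains to prove Zariski density. The orbit of $\pi_v$ under the monodromy of the normalization of $C \cap X^\circ$ consists of Hodge classes of fixed norm in a fixed lattice, so it is finite. On a finite cover of that normalization, $W$ is therefore a subvariation of $P_1$ with Hodge numbers $(1,2)$, and its projective monodromy is induced by elements of $\Gam_Y$. Pass to a further cover so that the Zariski closure of the monodromy is connected.

If $W$ were reducible, then it would be a direct sum of proper subvariations, one of which contains the line $w_1$. Then $\wt{C}$ would be a complex geodesic and $C$ would be totally geodesic, contrary to the first assertion. So $W$ is irreducible, and the Zariski closure of its monodromy in $\PGL_3(\bbC)$ is either the whole group or a conjugate of $\PO_3(\bbC)$. In the second case $W \cong W^* \otimes \chi$ for a character $\chi$, which is unitary by comparing determinants. Uniqueness of the variation would then equate the Hodge numbers $(1,2)$ and $(2,1)$. Hence the closure is $\PGL_3(\bbC)$, which proves the third assertion.
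\end{proof}

\end{document}
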